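\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\DeclareMathOperator{\diam}{diam}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\Gsf}{\mathsf G}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Zs}{\mathsf Z}
\newcommand{\ns}{\mathsf n}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}

\title{Orbital counting without transversality}
\author{Claude}
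\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the normalized orbital counting function of a discrete subgroup of a semisimple Lie group, taken with respect to a linear functional, converges as soon as the group has one contracting element. We deduce orbital asymptotics for all irreducible linear reflection groups which are not virtually abelian, for rank one convex cocompact groups in projective geometry, and for extended geometrically finite groups with divergent peripheral subgroups. We also count the real roots of Kac--Moody algebras of arbitrary signature. These results extend work of Sambarino and of Canary--Zhang--Zhu--Zimmer beyond the class of transverse groups.
\end{abstract}

\maketitle

\section{Introduction}

Roblin \cite{Ro} proved that if a discrete isometry group of a CAT$(-1)$ space has non-arithmetic length spectrum and critical exponent $\delta$, then the number of orbit points in a ball of radius $R$, divided by $e^{\delta R}$, converges. For geometrically finite subgroups of rank one Lie groups the limit is positive.

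In a semisimple Lie group $\Gsf$ of higher rank, one fixes a symmetric set $\theta$ of simple roots and a linear functional $\phi\in\mathfrak a_\theta^*$, and studies
\[
N(R):=\#\{\gamma\in\Gamma:\phi(\kappa_\theta(\gamma))\le R\},
\]
where $\kappa_\theta$ is the $\theta$-Cartan projection. The basic example is counting matrices by their norm. Sambarino \cite{Sa} found the asymptotics of $N(R)$ for Anosov groups. Canary, Zhang, Zhu and Zimmer \cite{CZZZ} did so for relatively Anosov groups, and more generally for transverse groups with finite BMS measure.

Transversality forces $\Gamma$ to act as a convergence group, and many of the groups one would call geometrically finite in higher rank do not satisfy it. Linear reflection groups, for instance, have finite-sided fundamental domains but need not even be relatively hyperbolic. In this paper we replace transversality by a condition on one element. Let
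\[
|g|:=\sum_{\alpha\in\theta}\omega_\alpha(\kappa(g)),
\]
where the $\omega_\alpha$ are the fundamental weights. We call a $\theta$-loxodromic element $f\in\Gamma$ \emph{$\theta$-contracting} if there is $D>0$ so that for each $\gamma\in\Gamma$ there is a sign $\pm$ with
\[
|\gamma f^{\pm n}|\ge|\gamma|+|f^n|-D\quad\text{for all }n\ge0.
\]
In a $\mathsf P_\theta$-transverse group every loxodromic element is $\theta$-contracting, since each limit flag is transverse to one of its two fixed points.

\begin{theorem}\label{thm:limit}
Suppose that $\Gamma\subset\Gsf$ is discrete, is not virtually cyclic, and has a $\theta$-contracting element. If $\phi\in\mathfrak a_\theta^*$ has finite critical exponent $\delta:=\delta_\Gamma^\phi$, then $\delta>0$ and
\[
C_\Gamma^\phi:=\lim_{R\to\infty}e^{-\delta R}N(R)
\]
exists and is finite.
\end{theorem}

We do not assume that $\Gamma$ is finitely generated, Zariski dense or $\mathsf P_\theta$-divergent. Some hypothesis is needed, since for $\SL(2,\Zb)\times\SL(2,\Zb)$ and the sum of the fundamental weights $N(R)$ has order $Re^{2R}$.

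We show that the limit is positive for three families of groups. The first consists of Vinberg's linear reflection groups \cite{Vi}, which include the Tits representations of all finitely generated Coxeter groups.

\begin{theorem}\label{thm:reflection}
If $W\subset\SL^\pm(d,\Rb)$ is a linear reflection group which has connected Coxeter diagram and is not virtually abelian, then there is $\delta>0$ so that for any norm on the space of matrices there is $C>0$ with
\[
\#\{w\in W:\norm w\le T\}\sim CT^\delta .
\]
\end{theorem}

Roots have large stabilizers, so counting them requires a further argument.

\begin{theorem}\label{thm:roots}
Let $A$ be an indecomposable generalized Cartan matrix whose Weyl group is not virtually abelian, and let $\delta$ be the exponent of the Weyl group in Theorem \ref{thm:reflection}. If $\delta>1$, or if $A$ has no affine principal submatrix, then there is $C>0$ so that
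\[
\#\{\text{positive real roots of height at most }T\}\sim CT^\delta .
\]
\end{theorem}

An affine subsystem by itself has on the order of $T$ such roots, which explains the hypothesis.

The other two families are Weisman's extended geometrically finite groups \cite{We} and convex cocompact groups in projective space. Definitions are recalled in Section \ref{sec:gf}.

\begin{theorem}\label{thm:gf}
Suppose that $\Gamma$ is discrete and not virtually cyclic, and that $\phi\in\mathfrak a_\theta^*$ has finite critical exponent $\delta$. Then $N(R)\sim Ce^{\delta R}$ with $C>0$ in each of the following cases.
\begin{enumerate}
\item $\Gamma$ is non-elementary and extended geometrically finite with respect to $\mathsf P_\theta$, and each peripheral subgroup $H$ either satisfies $\delta_H^\phi<\delta$ or has divergent Poincar\'e series at $\delta_H^\phi$.
\item $\Gamma\subset\SL^\pm(d,\Rb)$ preserves a properly convex domain, acts cocompactly on a non-empty closed convex subset of it, and has a rank one element, and $\theta=\{\alpha_1,\alpha_{d-1}\}$.
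\end{enumerate}
\end{theorem}

Relatively Anosov groups satisfy (1) by \cite{We,CZZ}, so we recover \cite[Thm.\ 1.1]{CZZZ}. By Zimmer's rank rigidity theorem \cite{Zi}, case (2) includes every group dividing an irreducible non-symmetric domain.

Theorem \ref{thm:limit} is a consequence of an equidistribution theorem. Here $U_\theta(\gamma)\in\Fc_\theta$ is the Cartan flag of $\gamma$, and $\Dc_x$ is the Dirac mass at $x$.

\begin{theorem}\label{thm:equi}
Under the hypotheses of Theorem \ref{thm:limit}, $\delta>0$ and there are $C\ge0$ and probability measures $\bar\mu,\mu$ on $\Fc_\theta$ so that, as $R\to\infty$,
\[
\Theta_R:=e^{-\delta R}\sum_{\gamma\in\Gamma}\Dc_{U_\theta(\gamma^{-1})}\otimes\Dc_{U_\theta(\gamma)}\otimes\Dc_{\phi(\kappa_\theta(\gamma))-R}
\longrightarrow C\,\bar\mu\otimes\mu\otimes\delta e^{\delta r}dr
\]
weakly on $\Fc_\theta^2\times(-\infty,r_0]$ for every $r_0$. If $C>0$, then $\mu$ and $\bar\mu$ are conformal of dimension $\delta$ for $\phi$ and for its opposite $\bar\phi$.
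\end{theorem}

The proof uses no flow space. Its main tool is a unique factorization of the elements of $\Gamma$ into ``primes'', which we extract from the sharp projection axioms of Bestvina, Bromberg, Fujiwara and Sisto \cite{BBFS}. This turns counting into a renewal problem. Once the limit is known to exist, its positivity follows from a coarse inequality of the form $N(R+R')\lesssim N(R)N(R')$. For reflection groups, we prove this inequality by showing that an element can be split at any prescribed norm, up to a factor in a product of affine subgroups.

\medskip\noindent
{\bf Historical remarks:}
For reflection groups of Lorentzian signature, Theorem \ref{thm:reflection} follows from the work of Lax--Phillips \cite{LP} and Roblin \cite{Ro}. For Anosov reflection groups, which are characterized in \cite{DGKLM}, it follows from \cite{Sa}. The model for Theorem \ref{thm:roots} is the counting of vectors in orbits of Kleinian groups by Kontorovich--Oh \cite{KO} and Oh--Shah \cite{OS}, where the threshold $\delta>1$ also appears.

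Roblin's theorem was extended to rank one CAT$(0)$ spaces by Link \cite{Li} and to rank one Hilbert geometries by Blayac \cite{Bl}. In particular, the analogue of Theorem \ref{thm:gf}(2) for the Hilbert distance on a convex cocompact rank one manifold is due to Blayac. Coarse growth estimates for groups with contracting elements were developed by Arzhantseva--Cashen--Tao \cite{ACT} and Yang \cite{Ya}. Lemmas \ref{lem:axioms} and \ref{lem:extension} adapt standard arguments from that theory, and Lemma \ref{lem:summable} adapts the gap argument of Dal'bo--Otal--Peign\'e \cite{DOP}. Renewal theory was brought to orbital counting by Lalley \cite{La}.

Our results concern linear functionals and matrix norms, and we do not treat the Riemannian distance on the symmetric space. For counting in Euclidean balls for transverse groups, see Edwards--Lee--Oh \cite{ELO} and Kim--Oh--Pan \cite{KOP}.

\section{Background}

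Let $\Gsf$ be connected and semisimple, with finite center and no compact factors. Our Lie-theoretic notation is that of \cite[Sec.\ 2]{CZZZ}. We write $X\lesssim Y$ for $X=O(Y)$, and $X\asymp Y$ when $X\lesssim Y\lesssim X$.

\subsection{Tits representations}
For each $\alpha\in\theta$ there is an irreducible representation of $\Gsf$ on a Euclidean space $V_\alpha$, with operator norm $\norm\cdot_\alpha$, with the following properties.
\begin{itemize}
\item $\log\norm g_\alpha$ is a fixed positive multiple of $\omega_\alpha(\kappa(g))$, and $\norm{\wedge^2g}_\alpha=e^{-\alpha(\kappa(g))}\norm g_\alpha^2$.
\item There are equivariant analytic embeddings $x\mapsto([v_\alpha(x)])_\alpha$ and $x\mapsto([\xi_\alpha(x)])_\alpha$ of $\Fc_\theta$ into $\prod\mathbb P(V_\alpha)$ and $\prod\mathbb P(V_\alpha^*)$. Flags $x,y$ are transverse exactly when $\xi_\alpha(x)v_\alpha(y)\ne0$ for all $\alpha$.
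\item Using unit representatives, on $V_\alpha$ we have
\begin{equation}\label{eq:rankone}
g/\norm g_\alpha=\pm\, v_\alpha(U_\theta(g))\otimes\xi_\alpha(U_\theta(g^{-1}))+O(e^{-\alpha(\kappa(g))}).
\end{equation}
\end{itemize}
An element is $\theta$-loxodromic when it is proximal on each $V_\alpha$, and then its inverse is too. We also allow $\Gsf=\SL^\pm(d,\Rb)$ with $d\ge3$ and $\theta=\{\alpha_1,\alpha_{d-1}\}$, where the standard representation and its dual have these properties.

Write
\[
|g|_\phi:=\phi(\kappa_\theta(g))=\sum_{\alpha\in\theta}c_\alpha\log\norm g_\alpha,\qquad
\sigma(g,z):=\sum_{\alpha\in\theta}c_\alpha\log\frac{\norm{gz_\alpha}}{\norm{z_\alpha}},
\]
where $z=(z_\alpha)$ is a tuple of non-zero vectors. For a flag $x$, we use $z_\alpha=v_\alpha(x)$. A measure $\mu$ on $\Fc_\theta$ is \emph{conformal} of dimension $\delta$ for $\phi$ if $d\gamma^{-1}_*\mu=e^{-\delta\sigma(\gamma,\cdot)}d\mu$ for all $\gamma\in\Gamma$. For $\mathcal T\subset\Gamma$ let $Q_{\mathcal T}(s):=\sum_{\gamma\in\mathcal T}e^{-s|\gamma|_\phi}$. The critical exponent $\delta_\Gamma^\phi$ is the infimum of those $s>0$ with $Q_\Gamma(s)<\infty$.

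The function $d(g,h):=|g^{-1}h|$ is a pseudo-metric. Each $\norm\cdot_\alpha$ is submultiplicative, so $|gh|=|g|+|h|+O(1)$ implies
\[
\norm{gh}_\alpha\asymp\norm g_\alpha\norm h_\alpha\quad\text{and}\quad|gh|_\phi=|g|_\phi+|h|_\phi+O(1).
\]
If $\delta_\Gamma^\phi<\infty$, then $|\cdot|_\phi$ and $|\cdot|$ have finite sublevel sets in $\Gamma$.

\subsection{Projection axioms}
Let $\mathbb Y$ be a collection of geodesic metric spaces, with a non-empty set $\pi_Y(X)\subset Y$ given for all distinct $X,Y\in\mathbb Y$. Let $d_Y(X,Z):=\diam(\pi_Y(X)\cup\pi_Y(Z))$. The \emph{projection axioms} with constant $K$ are:
\begin{itemize}
\item[(P0)] $\diam\pi_Y(X)\le K$.
\item[(P1)] If $d_Y(X,Z)>K$, then $d_X(Y,Z)\le K$.
\item[(P2)] Given $X$ and $Z$, only finitely many $Y$ have $d_Y(X,Z)>K$.
\end{itemize}

\begin{theorem}[{\cite[Sec.\ 4]{BBFS}, see also \cite[Sec.\ 2]{BBF}}]\label{thm:BBFS}
If the projection axioms hold, then one can replace the sets $\pi_Y(X)$ by sets at uniformly bounded Hausdorff distance, and increase $K$, so that {\rm(P0)} and {\rm(P2)} still hold and
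\begin{itemize}
\item[{\rm(P1$'$)}] if $d_Y(X,Z)>K$, then $\pi_X(Y)=\pi_X(Z)$.
\end{itemize}
A group preserving the metrics and the old projections preserves the new ones.
\end{theorem}

\section{The proof of Theorem \ref{thm:equi}}

Fix $\Gamma$, $\phi$, $\delta$ and a $\theta$-contracting element $f$ as in Theorem \ref{thm:limit}. There are three steps. We first verify the projection axioms for the translates of $\ang f$. We then obtain the factorization into primes, and show that the Poincar\'e series of the primes converges at $\delta$. Finally we prove a renewal theorem for products of primes.

\subsection{Projecting to the axis}
On $V_\alpha$ we have
\begin{equation}\label{eq:prox}
f^n=\lambda_\alpha^n(\Pi_\alpha+o(1))\quad\text{as }n\to+\infty,
\end{equation}
where $\Pi_\alpha=v_\alpha\otimes\xi_\alpha$ is a rank one projection. Hence $|f^n|=t_0|n|+O(1)$ for some $t_0>0$. For $g\in\Gamma$, let $r(g):=\min_nd(g,f^n)$, and choose $\pi(g)\in\Zb$ attaining the minimum.

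\begin{lemma}\label{lem:tree}
There is $n_0$ so that the following hold for all $g,h\in\Gamma$.
\begin{enumerate}
\item $d(g,f^n)=r(g)+t_0|n-\pi(g)|+O(1)$ for all $n\in\Zb$.
\item If $\pi(h)-\pi(g)\ge n_0$, then $d(g,h)=r(g)+t_0(\pi(h)-\pi(g))+r(h)+O(1)$. If in addition $\pi(g)\le0\le\pi(h)$, then $|g^{-1}h|=|g|+|h|+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $m>0$ with $|f^m|>D$, and apply the definition of a contracting element to $g^{-1}f^{\pi(g)+m}$. The minus sign would contradict the choice of $\pi(g)$, so the sign is plus. With the triangle inequality this gives (1) for $n\ge\pi(g)$. The other case is symmetric.

For (2), write $g^{-1}h=af^nb$ with $a=g^{-1}f^{\pi(g)}$ and $b=f^{-\pi(h)}h$. By (1), $\norm{af^j}_\alpha\asymp\norm a_\alpha\norm{f^j}_\alpha$ and $\norm{f^jb}_\alpha\asymp\norm{f^j}_\alpha\norm b_\alpha$ for all $j$. Letting $j\to+\infty$ gives
\begin{equation}\label{eq:generic}
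\norm{av_\alpha}\asymp\norm a_\alpha,\qquad\norm{\xi_\alpha b}\asymp\norm b_\alpha .
\end{equation}
By \eqref{eq:prox}, $\norm{af^nb}_\alpha\asymp\norm a_\alpha|\lambda_\alpha|^n\norm b_\alpha$ once $n$ exceeds a fixed $n_0$. This is the first claim, and the second then follows from (1).
\end{proof}

Let $E$ be the group of $g\in\Gamma$ such that $gf^kg^{-1}=f^m$ for some non-zero $k,m$.

\begin{lemma}\label{lem:axioms}
The index $[E:\ang f]$ is finite. Give each coset $Y\in\Gamma/E$ the metric of a fixed Cayley graph of $E$, and let $\pi_Y(X)$ be the set of elements of $Y$ which are $d$-closest to some element of $X$. Then the projection axioms hold.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:tree}(2), the jumps of $k\mapsto\pi(gf^k)$ are bounded independently of $g$. So if $\pi(gf^j)-\pi(gf^i)$ is large, then for many $k$ between $i$ and $j$ the integer $\pi(gf^k)$ lies between these two values, at distance at least $n_0$ from both. For such $k$,
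\[
2r(gf^k)=d(gf^i,gf^k)+d(gf^k,gf^j)-d(gf^i,gf^j)+O(1)=O(1).
\]
Thus the elements $f^{-\pi(gf^k)}gf^k$ lie in a fixed finite set. If two of them coincide, then $g\in E$. Hence $\pi(g\ang f)$ has uniformly bounded diameter for $g\notin E$. For $g\in E$ it is unbounded, so the same argument shows that $E$ consists of finitely many double cosets of $\ang f$. Each is a finite union of cosets, by the definition of $E$. This proves the first claim and (P0).

Suppose that $d_Y(X,Z)$ is large. Fix $z\in Z$ and a closest element $y\in Y$. Lemma \ref{lem:tree} gives
\[
d(x,z)=d(x,y)+d(y,z)+O(1)\quad\text{for all }x\in X.
\]
By Lemma \ref{lem:tree}(1), translated to $X$, the elements of $X$ closest to $y$ and to $z$ are a bounded distance apart. This is (P1). For fixed $x$ and $z$ the same identity confines $y$ to a finite set, which gives (P2).
\end{proof}

From now on $\pi_Y$ denotes the projections given by Theorem \ref{thm:BBFS}. Replacing each of them by the set of vertices within distance one, and increasing $K$, we may assume that they are finite subsets of $\Gamma$. For $g\notin E$ let $P(g):=\pi_E(gE)$. Then $P(ege')=eP(g)$ for $e,e'\in E$. Axioms (P0) and (P1$'$), applied to $E$, $gE$ and $ghE$, show that for $g,h\notin E$,
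\begin{equation}\label{eq:rule}
\diam\big(P(g^{-1})\cup P(h)\big)>K\ \Longrightarrow\
\begin{cases}gh\notin E,\quad P(gh)=P(g),\\ P((gh)^{-1})=P(h^{-1}).\end{cases}
\end{equation}

\subsection{Factorization into primes}
Since $\Gamma$ is not virtually cyclic, there is $g_0\notin E$. Let $L$ be a large integer, set $P_\pm:=f^{\pm L}P(g_0)$, and define
\[
\Ac:=\{a\notin E:P(a^{-1})=P_-\},\quad\Bc:=\{b\notin E:P(b)=P_+\},\quad\Sc:=\Ac\cap\Bc.
\]
We require that $f^L$ and $f^{2L}$ move every point of $E$ by more than $2K$. By \eqref{eq:rule}, $\Ac\Sc\subset\Ac$ and $\Sc\Bc\subset\Bc$, and $\Sc$ is a semigroup not containing the identity.

For $a\in\Ac$ and $b\in\Bc$ we have $\pi(a^{-1})=-L+O(1)$ and $\pi(b)=L+O(1)$. So \eqref{eq:prox} and \eqref{eq:generic} give
\begin{equation}\label{eq:close}
\norm{a-a\Pi_\alpha}_\alpha\le\epsilon\norm a_\alpha,\qquad\norm{b-\Pi_\alpha b}_\alpha\le\epsilon\norm b_\alpha,
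\end{equation}
where $\epsilon\to0$ as $L\to\infty$. In particular, each $s\in\Sc$ acts on $V_\alpha$ as a multiple of $\Pi_\alpha+O(\epsilon)$. Let
\[
\Zs:=\prod_{\alpha\in\theta}\{z\in V_\alpha:\xi_\alpha(z)=1,\ \norm{z-v_\alpha}\le1\}.
\]
By \eqref{eq:close}, we can fix $L$ so large that the following hold uniformly for $a\in\Ac$, $b\in\Bc$ and $s,s_i\in\Sc$.
\begin{itemize}
\item[(S1)] $\norm{ab}_\alpha\asymp\norm a_\alpha\norm b_\alpha$. Also $s$ is proximal on $V_\alpha$, with spectral radius $\asymp\norm s_\alpha$.
\item[(S2)] $\sigma(a,\cdot)$ is uniformly Lipschitz on $\Zs$, and equals $|a|_\phi+O(1)$.
\item[(S3)] The projective action of $s$ is a $\frac12$-Lipschitz self-map of $\Zs$, and $\sigma(s,\cdot)\ge1$ on $\Zs$.
\item[(S4)] $e^{-\alpha(\kappa(\gamma))}\lesssim2^{-k}$ if $\gamma=as_1\cdots s_kb$. Either of $a,b$ may be omitted.
\end{itemize}
For the inequality in (S3), note that $|s|\ge t_0L-O(1)$ and that $|\cdot|_\phi$ is proper. For (S4), use (S1) and $\norm{\wedge^2s}_\alpha\lesssim\epsilon\norm s_\alpha^2$.

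A \emph{cut} of $\gamma\in\Gamma$ is an element $c\in\Ac$ with $c^{-1}\gamma\in\Bc$. Equivalently,
\[
\pi_{cE}(E)=cP_-\quad\text{and}\quad\pi_{cE}(\gamma E)=cP_+ .
\]
We call $\gamma$ \emph{prime} if it has no cut, and let $\Pc$ be the set of primes in $\Sc$. Let $k(\gamma)$ be the number of cosets in $\Gamma/E$ containing a cut of $\gamma$, which is finite by (P2). Let $F\subset E$ be the finite group preserving both $P_-$ and $P_+$, and let $q:=\#F$.

\begin{proposition}\label{prop:factor}
If $k(\gamma)=k\ge1$, then there are exactly $q^k$ ways to write
\[
\gamma=a\,p_1\cdots p_{j}\,b
\]
with $j\ge0$, $p_i\in\Pc$, and $a\in\Ac$ and $b\in\Bc$ prime. All of them have $j=k-1$.
\end{proposition}

\begin{proof}
If $c$ is a cut, then the cuts in $cE$ form the coset $cF$. Let $c,c'$ be cuts in distinct cosets $Y,Y'$, and put $X=E$ and $Z=\gamma E$. Since $d_Y(X,Z)>2K$, either $d_Y(X,Y')>K$ or $d_Y(Y',Z)>K$. In the first case (P1$'$) gives $\pi_{Y'}(Y)=\pi_{Y'}(X)$. Then $d_{Y'}(Y,Z)>K$, and (P1$'$) applies again. We obtain
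\begin{equation}\label{eq:order}
\pi_{Y'}(Y)=\pi_{Y'}(X),\qquad\pi_Y(Y')=\pi_Y(Z),
\end{equation}
which says that $c^{-1}c'\in\Sc$. In the second case $c'^{-1}c\in\Sc$ by symmetry. Since $\Sc=F\Sc F$ is a semigroup without identity, the relation $c^{-1}c'\in\Sc$ totally orders the cosets containing cuts.

Taking partial products therefore identifies factorizations $\gamma=as_1\cdots s_jb$, where $a\in\Ac$, $s_i\in\Sc$ and $b\in\Bc$, with increasing sequences of cuts. By \eqref{eq:rule}, a factor fails to be prime exactly when another cut can be inserted in the corresponding gap. So factorizations into primes correspond to choices of one cut from each of the $k$ cosets.
\end{proof}

\begin{lemma}\label{lem:extension}
There are a finite set $F_0\subset\Gamma$ and an integer $k_0$ so that for each $\gamma\notin E$ there are $g,h\in F_0$ with $g\gamma h\in\Sc$. If $\gamma$ is prime, then $k(g\gamma h)\le k_0$.
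\end{lemma}

\begin{proof}
Let $b_0=f^Lg_0\in\Bc$ and $a_0=g_0^{-1}f^L\in\Ac$. For some $e\in\{1,f^L\}$ the set $P(b_0^{-1})\cup eP(\gamma)$ has diameter more than $K$, and then $b_0e\gamma\in\Bc$ by \eqref{eq:rule}. In the same way $b_0e\gamma e'a_0\in\Sc$ for some $e'\in\{1,f^L\}$.

Translate by $g^{-1}$ the cosets containing cuts of $g\gamma h$. They satisfy \eqref{eq:order} with $X=g^{-1}E$ and $Z=\gamma hE$. Discard $E$, $\gamma E$, and every $Y$ with $d_Y(X,E)>K$ or $d_Y(\gamma E,Z)>K$. By (P2), we have discarded a bounded number. Suppose that three cosets $Y<Y'<Y''$ remain. Then
\[
d_Y(E,Y')\ge d_Y(X,Y')-d_Y(X,E)>K,
\]
so $\pi_{Y'}(E)=\pi_{Y'}(Y)=\pi_{Y'}(X)$. Using $Y''$, we likewise get $\pi_{Y'}(\gamma E)=\pi_{Y'}(Z)$. So $Y'$ contains a cut of $\gamma$.
\end{proof}

\begin{lemma}\label{lem:summable}
We have $\delta>0$. Moreover $Q_{\mathcal T}(\delta)<\infty$ in each of the following cases:
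\begin{enumerate}
\item $\mathcal T=\{\gamma\in\Gamma:k(\gamma)\le k\}$ for some $k$;
\item $\mathcal T$ is a subgroup $H$ with $\pi(H)$ bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a set $\mathcal T$ has the following property: for all $j$, the product map $\mathcal T^j\to\Gamma$ is at most $C^j$-to-one and $|t_1\cdots t_j|_\phi\le\sum|t_i|_\phi+Cj$. Then $Q_{\mathcal T}(s)^j\le(Ce^{sC})^jQ_\Gamma(s)$ for $s>\delta$. Letting $j\to\infty$ and then $s\to\delta$ shows that $Q_{\mathcal T}(\delta)<\infty$.

By Proposition \ref{prop:factor} and (S1), this applies to $\Pc$. So the series converges at $\delta$ over $\{s\in\Sc:k(s)\le k_0\}$, and hence, by Lemma \ref{lem:extension}, over the primes outside $E$. These primes form a non-empty $E$-invariant set. It is infinite, so $\delta>0$. Since $|\cdot|_\phi$ is proper, $|f^{\pm n}|_\phi=n\tau_\pm+O(1)$ with $\tau_\pm>0$, and so $Q_E(\delta)<\infty$. Now (1) follows from Proposition \ref{prop:factor} and (S1).

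For (2), note that $H\cap E$ is finite, and take $\mathcal T=(H\smallsetminus E)f^n$ with $n$ large. By \eqref{eq:rule} and induction, $P(t_1\cdots t_j)=P(t_1)$, and Lemma \ref{lem:tree} gives the required additivity. Suppose that two products, beginning with $hf^n$ and $h'f^n$, are equal. Append an element of $\mathcal T$ to both. We get $f^nt=h^{-1}h'f^nt'$, where $t$ and $t'$ are non-empty products. If $h^{-1}h'\notin E$, then \eqref{eq:rule} gives $f^nP(t)=P(h^{-1}h')$, which is impossible for large $n$. So the product map is at most $\#(H\cap E)^j$-to-one.
\end{proof}

\subsection{The renewal step}
For $s\in\Sc$ let $\tau(s):=\phi(\lambda_\theta(s))$, which is the value of $\sigma(s,\cdot)$ at the fixed point of $s$ in $\Zs$. For Zariski dense groups the next lemma follows from a theorem of Benoist \cite{Be}.

\begin{lemma}\label{lem:nonarith}
The set $\tau(\Sc)$ generates a dense subgroup of $\Rb$.
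\end{lemma}

\begin{proof}
Suppose that $\tau(\Sc)\subset c\Zb$. Fix $s\in\Sc$, let $\Pi'_\alpha$ be the spectral projection onto its top eigenline in $V_\alpha$, and let $u_\alpha(n):=\operatorname{tr}(\Pi'_\alpha f^n)$. For large $|n|$, \eqref{eq:rule} shows that $sf^ns\in\Sc$. Apply (S1) to $s^{k-1}(sf^ns)s^{k-1}$, divide by the spectral radius of $s^{2k}$, and let $k\to\infty$. We find that
\[
|u_\alpha(n)|\asymp\norm{f^n}_\alpha\quad\text{and}\quad\sum c_\alpha\log|u_\alpha(n)|\in c\Zb\qquad\text{for large }|n|.
\]

Grade the ring of exponential polynomial sequences by giving $n^j\lambda^n$ the degree $\log|\lambda|$. Both $f$ and $f^{-1}$ are proximal, so the first estimate shows that both extreme eigenvalues $\lambda_\alpha,\lambda_\alpha^-$ of $f$ occur in $u_\alpha$. Thus $u_\alpha(n)=a_\alpha\lambda_\alpha^n(1+w_\alpha(n))$, where all terms of $w_\alpha$ have negative degree. The lowest component of $w_\alpha$ is a non-zero multiple of $(\lambda_\alpha^-/\lambda_\alpha)^n$. Let $x_\alpha$ be its degree.

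The sequence $\sum c_\alpha\log(1+w_\alpha(n))$ tends to zero and its second differences lie in $c\Zb$. So it is eventually affine, and hence eventually zero. Expand it as a formal series ordered by degree. Truncations of this series approximate the sequence to arbitrarily high exponential order, and a non-zero homogeneous sequence of degree $x$ is not $o(e^{xn})$. Hence the formal series is zero.

Let $\partial$ be the derivation which multiplies each homogeneous component by its degree. Applying $\partial$ and clearing denominators gives
\[
\sum_\alpha c_\alpha\,\partial w_\alpha\prod_{\beta\ne\alpha}(1+w_\beta)=0 .
\]
The component of degree $\sum x_\alpha$ yields $\sum c_\alpha x_\alpha=0$. But $\sum c_\alpha x_\alpha=-\tau_+-\tau_-<0$.
\end{proof}

For $z\in\Zs$, define a measure on $\Zs\times\Rb$ by
\[
\Uc_z:=\sum_{j\ge0}q^{-j}\sum_{p_1,\dots,p_j\in\Pc}e^{-\delta\sigma(p_1\cdots p_j,z)}\,\Dc_{p_1\cdots p_jz}\otimes\Dc_{\sigma(p_1\cdots p_j,z)} .
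\]
The proof of the next proposition follows the classical proof of the renewal theorem by the maximum principle (see \cite[Ch.\ XI]{Fe}), which needs no moment assumption.

\begin{proposition}\label{prop:renewal}
Suppose that $Q_\Gamma(\delta)=\infty$. Then $\Uc_z(\Zs\times[t,t+1])$ is bounded uniformly in $z$ and $t$. There are a continuous function $h>0$ and a finite, possibly zero, measure $\nu$ on $\Zs$ so that for all $\chi\in C_c(\Zs\times\Rb)$,
\[
\lim_{t\to\infty}\int\chi(z',r-t)\,d\Uc_z(z',r)=h(z)\iint\chi\,d\nu\,dr .
\]
\end{proposition}

\begin{proof}
For $s\ge\delta$ let $\mathcal L_su(z):=q^{-1}\sum_{p\in\Pc}e^{-s\sigma(p,z)}u(pz)$. This is a bounded operator on $C(\Zs)$, by Lemma \ref{lem:summable}. For large $C$, the positive functions with $C$-Lipschitz logarithm form a convex cone with compact base, and $\mathcal L_\delta$ preserves this cone by (S2) and (S3). Schauder's theorem gives a Lipschitz function $h>0$ with $\mathcal L_\delta h=\lambda h$.

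By Lemma \ref{lem:extension}, $Q_\Sc(\delta)=\infty$, so $\lambda\ge1$. If $\lambda>1$, then $\mathcal L_sh\ge h$ for some $s>\delta$, and $Q_\Sc(s)=\infty$, which is false. So $\lambda=1$, and
\[
\mathsf p_p(z):=q^{-1}e^{-\delta\sigma(p,z)}h(pz)/h(z)
\]
are the transition probabilities of a Markov chain $(z,r)\mapsto(pz,r+\sigma(p,z))$. The occupation measure of the chain started at $(z,0)$ is $h\,\Uc_z/h(z)$. Each step increases $r$ by at least one, which proves the uniform bound.

We may now assume that $\chi\ge0$ is Lipschitz. Let
\[
u(z,t):=h(z)^{-1}\int\chi(z',r-t)\,d\Uc_z(z',r).
\]
This function is bounded and vanishes for very negative $t$. Comparing term by term, using (S2), (S3) and the uniform bound, shows that it is Lipschitz. It satisfies
\begin{equation}\label{eq:renewal}
u(z,t)=\frac{\chi(z,-t)}{h(z)}+\sum_p\mathsf p_p(z)\,u(pz,t-\sigma(p,z)).
\end{equation}
Let $m$ be a stationary probability measure for the chain on $\Zs$. It is supported on $\Zs_\infty:=\bigcap_j\overline{\Pc^j\Zs}$. Integrate \eqref{eq:renewal} against $m$ and over $t\le T$. By stationarity, for large $T$,
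\begin{equation}\label{eq:conservation}
\int\sum_p\mathsf p_p(z)\int_0^{\sigma(p,z)}u(pz,T-r)\,dr\,dm(z)=\iint\frac\chi h\,dm\,dr=:I .
\end{equation}

Let $M$ be either $\limsup_{t\to\infty}\max_zu(z,t)$ or $\liminf_{t\to\infty}\min_zu(z,t)$. For some $t_n\to\infty$ the translates $u(\cdot,\cdot+t_n)$ converge to a Lipschitz function $u_\infty$ which has the global extremum $M$ at a point $(z_0,0)$. It satisfies \eqref{eq:renewal} without the first term on the right. Hence
\[
u_\infty(sz_0,-\sigma(s,z_0))=M\quad\text{for all }s\in\Sc .
\]
Fix $z\in\Zs_\infty$ and $\epsilon>0$, and choose $s_0\in\Sc$ mapping $\Zs$ into the $\epsilon$-ball about $z$. By Lemma \ref{lem:nonarith}, there are $s_1,\dots,s_l\in\Sc$ so that the $\tau(s_i)$ generate an $\epsilon$-dense subgroup. By (S2) and (S3),
\[
\sigma(s_0s_1^{n_1}\cdots s_l^{n_l},z_0)-\sum n_i\tau(s_i)
\]
converges as $\min n_i\to\infty$. So the numbers $\sigma(s_0s,z_0)$ with $s\in\Sc$ are $3\epsilon$-dense in a half-line. It follows that $u_\infty(z,t)\to M$ as $t\to-\infty$. By equicontinuity and a diagonal argument, there are $T_n\to\infty$ with $u(\cdot,\cdot+T_n)\to M$ on $\Zs_\infty\times\Rb$.

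Let $\bar\sigma:=\int\sum_p\mathsf p_p(z)\sigma(p,z)\,dm(z)$, and take $T=T_n$ in \eqref{eq:conservation}. If $\bar\sigma<\infty$, dominated convergence gives $M=I/\bar\sigma$. If $\bar\sigma=\infty$, Fatou's lemma gives $M=0$. This holds for both choices of $M$, so the proposition holds with $d\nu=dm/(\bar\sigma h)$.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorems \ref{thm:equi} and \ref{thm:limit}]
If $Q_\Gamma(\delta)<\infty$, then $N(R)=o(e^{\delta R})$ and we take $C=0$. Assume that $Q_\Gamma(\delta)=\infty$. For $\psi_1,\psi_2\in C(\Fc_\theta)$ and $\chi\in C_c(\Rb)$, let
\[
I(R):=\sum_{\gamma\in\Gamma}e^{-\delta|\gamma|_\phi}\,\psi_1(U_\theta(\gamma^{-1}))\,\psi_2(U_\theta(\gamma))\,\chi(|\gamma|_\phi-R).
\]
Fix a large $k$, and let $\Ac_k$ and $\Bc_k$ consist of the elements of $\Ac$ and $\Bc$ with $k(\cdot)=k$. By Lemma \ref{lem:summable}, the elements with $k(\gamma)\le2k$ contribute $o(1)$ to $I(R)$. By Proposition \ref{prop:factor}, each other element can be written in exactly $q^{j+1}$ ways as
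\[
\gamma=ap_1\cdots p_jb,\qquad a\in\Ac_k,\quad p_i\in\Pc,\quad b\in\Bc_k,
\]
where $j=k(\gamma)-2k-1$. Let $z_b\in\Zs$ represent $U_\theta(b)$. By (S4), after normalization $a$ and $b$ are within $O(2^{-k})$ of rank one maps. So (S1), (S2) and \eqref{eq:rankone} show that the triples
\[
\big(U_\theta(\gamma^{-1}),\,U_\theta(\gamma),\,|\gamma|_\phi\big)\quad\text{and}\quad\big(U_\theta(b^{-1}),\,U_\theta(a),\,\sigma(ap_1\cdots p_j,z_b)+|b|_\phi\big)
\]
are within $O(2^{-k})$ of each other. Substituting the second for the first in $I(R)$ gives
\begin{multline*}
I_k(R):=q^{-1}\sum_{a\in\Ac_k,\,b\in\Bc_k}\psi_1(U_\theta(b^{-1}))\,\psi_2(U_\theta(a))\,e^{-\delta|b|_\phi}\\
\times\int e^{-\delta\sigma(a,z)}\chi\big(\sigma(a,z)+r+|b|_\phi-R\big)\,d\Uc_{z_b}(z,r).
\end{multline*}
By Proposition \ref{prop:renewal}, the terms are $O(e^{-\delta|a|_\phi-\delta|b|_\phi})$ uniformly in $R$, and these bounds are summable by Lemma \ref{lem:summable}. Using one fixed value of $k$, we first conclude that
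\begin{equation}\label{eq:window}
\sup_R\sum_{R\le|\gamma|_\phi\le R+1}e^{-\delta|\gamma|_\phi}<\infty .
\end{equation}
By uniform continuity, $\limsup_{R\to\infty}|I(R)-I_k(R)|$ therefore tends to zero as $k\to\infty$. Proposition \ref{prop:renewal} and dominated convergence give $I_k(R)\to\bar\mu_k(\psi_1)\mu_k(\psi_2)\int\chi$, where
\[
\bar\mu_k:=q^{-1}\sum_{b\in\Bc_k}e^{-\delta|b|_\phi}h(z_b)\Dc_{U_\theta(b^{-1})},\qquad
\mu_k:=\sum_{a\in\Ac_k}\nu(e^{-\delta\sigma(a,\cdot)})\Dc_{U_\theta(a)} .
\]
So $I(R)$ converges, and the measures $\bar\mu_k\otimes\mu_k$ converge. Their limit is a product measure, which we write as $\delta C\,\bar\mu\otimes\mu$. This proves the convergence of $\Theta_R$ against compactly supported functions. By \eqref{eq:window}, the $\Theta_R$-mass of $\{r\le-t\}$ is $O(e^{-\delta t})$, which gives the stated convergence. Taking the mass of $\{r\le0\}$ gives Theorem \ref{thm:limit}.

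Suppose that $C>0$. By (S4) and Lemma \ref{lem:summable}, the elements with $\min_\alpha\alpha(\kappa(\gamma))$ bounded do not contribute to the limit. Fix $g\in\Gamma$. As $\min_\alpha\alpha(\kappa(\gamma))\to\infty$, \eqref{eq:rankone} shows that $U_\theta(g\gamma)$ approaches $gU_\theta(\gamma)$, and that $|g\gamma|_\phi-|\gamma|_\phi$ approaches $\sigma(g,U_\theta(\gamma))$. Reindexing $I(R)$ by $\gamma\mapsto g\gamma$ gives
\[
\int\psi_2\,d\mu=\int\psi_2(gx)e^{-\delta\sigma(g,x)}d\mu(x).
\]
So $\mu$ is conformal, and the argument for $\bar\mu$ is symmetric.
\end{proof}

Discrete subgroups of $\SL^\pm(d,\Rb)$ always have finite critical exponent for $\phi=\omega_1$. In this case Theorem \ref{thm:equi} and \eqref{eq:rankone} give the following statement, where $\norm\cdot$ is the operator norm.

\begin{corollary}\label{cor:norm}
Suppose that $\Gsf=\SL^\pm(d,\Rb)$ and $\phi=\omega_1$. If $\psi$ and $\rho>0$ are continuous functions on $\mathbb P(\operatorname{End}\Rb^d)$, then
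\[
\lim_{T\to\infty}T^{-\delta}\sum_{\rho(\gamma)\norm\gamma\le T}\psi(\gamma)=C_\Gamma^\phi\iint(\psi\rho^{-\delta})\big(v_{\alpha_1}(y)\otimes\xi_{\alpha_1}(x)\big)\,d\bar\mu(x)\,d\mu(y).
\]
\end{corollary}

We will check that the limit is positive by means of the following criterion.

\begin{lemma}\label{lem:fekete}
Let $0\le s<\delta$ and $M(R):=\sup_{0\le r\le R}e^{s(R-r)}N(r)$. Suppose that for some $C\ge1$ and all $R,R'\ge0$,
\[
N(R+R')\le C\,M(R+C)\,M(R'+C).
\]
Then $C_\Gamma^\phi>0$.
\end{lemma}

\begin{proof}
Since $e^{-sR}M(R)$ is non-decreasing, $M(R+R')$ satisfies the same bound. So $CM(R+2C)$ is submultiplicative. Its exponential growth rate is at least $\delta$, so it is at least $e^{\delta R}$. If $N(R)$ were $o(e^{\delta R})$, then $M(R)$ would be too.
\end{proof}

\section{The proof of Theorem \ref{thm:gf}}\label{sec:gf}

\subsection{Extended geometrically finite groups}
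Let $\Gamma\subset\Gsf$ be finitely generated and relatively hyperbolic, with Bowditch boundary $\partial\Gamma$. It is \emph{extended geometrically finite} \cite{We} if there are a closed invariant set $\Lambda\subset\Fc_\theta$, a continuous equivariant surjection $\zeta\colon\Lambda\to\partial\Gamma$, and open sets $O_z\supset\Lambda\smallsetminus\zeta^{-1}(z)$ in $\Fc_\theta$, so that:
\begin{itemize}
\item points in different fibers of $\zeta$ are transverse;
\item if $\gamma_n^{\pm1}\to z_\pm$, then $\gamma_n$ eventually maps any compact subset of $O_{z_-}$ into any neighborhood of $\zeta^{-1}(z_+)$.
\end{itemize}
One can choose $\zeta$ so that the fibers over conical limit points are singletons \cite[Sec.\ 4]{We}. Such a group need not be $\mathsf P_\theta$-divergent.

\begin{lemma}\label{lem:egf}
If $\gamma_n^{\pm1}\to z_\pm$, and $x_n\to x$ in $\Lambda$ with $\zeta(x)\ne z_-$, then $\norm{\gamma_nv_\alpha(x_n)}\asymp\norm{\gamma_n}_\alpha$. Consequently, if $g_n^{-1}$ and $h_n$ converge to distinct points of $\partial\Gamma$, then $|g_nh_n|=|g_n|+|h_n|+O(1)$.
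\end{lemma}

\begin{proof}
Choose $y\in\Lambda$ with $\zeta(y)\ne z_+$, and a compact neighborhood $O\subset O_{z_-}$ of $x$. By irreducibility and analyticity, $v_\alpha(O)$ spans $V_\alpha$. For large $n$, the set $\gamma_nO$ is uniformly transverse to $y$. Hence
\[
\norm{\gamma_n}_\alpha\asymp\sup_{x'\in O}\abs{\xi_\alpha(y)\gamma_nv_\alpha(x')}\le\norm{\xi_\alpha(y)\gamma_n}.
\]
Since $\zeta(\gamma_n^{-1}y)\to z_-$, the flags $\gamma_n^{-1}y$ and $x_n$ are uniformly transverse for large $n$. So the right side is comparable to $\abs{\xi_\alpha(y)\gamma_nv_\alpha(x_n)}$, which proves the first claim.

For the second, pass to a subsequence along which $g_n$ and $h_n^{-1}$ converge, and choose $x\in\Lambda$ with $\zeta(x)\ne\lim h_n^{-1}$. Apply the first claim to $(h_n,x)$ and to $(g_n,h_nx)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gf}(1)]
Let $f$ be loxodromic on $\partial\Gamma$, and let $x^\pm\in\Lambda$ be the points over its fixed points. Let $\lambda$ be the eigenvalue of $f$ on $v_\alpha(x^+)$. By Lemma \ref{lem:egf}, the maps $\lambda^{-n}f^n$ are bounded. All their limits have image in $\Rb v_\alpha(x^+)$, because $f^n$ contracts an open set to $x^+$. So $f$ is $\theta$-loxodromic. Each point of $\partial\Gamma$ differs from one of the points $\zeta(x^\pm)$, so Lemma \ref{lem:egf} and compactness show that $f$ is $\theta$-contracting.

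A peripheral subgroup $H$ accumulates only at its parabolic point. So Lemma \ref{lem:egf} gives $d(h,f^n)\ge|h|+|f^n|-O(1)$ for $h\in H$ and $n\in\Zb$, and $\pi(H)$ is bounded. By Lemma \ref{lem:summable}, $Q_H(\delta)<\infty$. Thus $\delta_H^\phi<\delta$ under either hypothesis. Choose $0<s'<s<\delta$ with $s'$ larger than each $\delta_H^\phi$.

A geodesic from $1$ to $\gamma$ in the Groves--Manning cusped space visits group elements $1=g_0,\dots,g_l=\gamma$. Each $g_i^{-1}g_{i+1}$ is a generator or lies in one of finitely many peripheral subgroups. If $g$ lies on a geodesic from $g'$ to $g''$, then $g^{-1}g'$ and $g^{-1}g''$ have zero Gromov product. So Lemma \ref{lem:egf} and compactness show that $|\cdot|_\phi$ is additive at each $g_i$, up to a uniform constant.

Suppose that $R<|\gamma|_\phi\le R+R'$. Write $\gamma=gph$, where $g$ is the last $g_i$ with $|g_i|_\phi\le R$, and $gp=g_{i+1}$. Then $|h|_\phi\le R'+C$. If $|g|_\phi>R-j-1$ and $|h|_\phi>R'+C-j'-1$, then $|p|_\phi\le j+j'+O(1)$. Hence
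\begin{align*}
N(R+R')&\lesssim N(R)+\sum_{j,j'\ge0}N(R-j)\,e^{s'(j+j')}N(R'+C-j')\\
&\lesssim M(R)\,M(R'+C),
\end{align*}
and Lemma \ref{lem:fekete} applies.
\end{proof}

\subsection{Groups preserving a cone}
For the rest of the paper, $\Gsf=\SL^\pm(d,\Rb)$ and $\theta=\{\alpha_1,\alpha_{d-1}\}$. If $f$ is $\theta$-loxodromic, let $v_\pm$ and $\xi_\pm$ be eigenvectors and eigencovectors for its largest and smallest eigenvalues, with $\xi_\pm(v_\pm)=1$.

\begin{lemma}\label{lem:cone}
Suppose that $\Gamma$ preserves closed convex cones $\Cc\subset\Rb^d$ and $\Cc'\subset(\Rb^d)^*$ which have non-empty interiors and pair non-negatively. Let $f\in\Gamma$ be $\theta$-loxodromic. Suppose that no non-zero $x\in\Cc$ is killed by both $\xi_\pm$, and that no non-zero $\xi\in\Cc'$ kills both $v_\pm$. Then $f$ is $\theta$-contracting.
\end{lemma}

\begin{proof}
On $\Cc'$ we have $\norm\xi\asymp|\xi(v_+)|+|\xi(v_-)|$. Applying this to $\xi f^{\pm n}$ shows that if $\xi\in\Cc'$ kills $v_\pm$, then $\xi\in\Rb\xi_\mp$. Likewise, if $x\in\Cc$ is killed by $\xi_\mp$, then $x\in\Rb v_\pm$.

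Fix interior points $o\in\Cc$ and $o'\in\Cc'$. Both cones are pointed and invariant, so $\norm{\gamma o}\asymp\norm\gamma\asymp\norm{o'\gamma}$. Suppose that the contracting property fails for $\gamma_n$ with $D=n$. Then $|\gamma_n|\to\infty$, and we may assume that
\[
o'\gamma_n/\norm{\gamma_n}\to\xi\ne0,\qquad\gamma_n^{-1}o/\norm{\gamma_n^{-1}}\to x\ne0 .
\]
Note that $\xi(x)=0$. Since the plus sign fails, either $\xi(v_+)=0$ or $\xi_-(x)=0$. That is, $\xi\in\Rb\xi_-$ or $x\in\Rb v_+$. Since the minus sign fails, $\xi\in\Rb\xi_+$ or $x\in\Rb v_-$. The only consistent combinations have $\xi(x)\ne0$, a contradiction.
\end{proof}

An automorphism of a properly convex domain $\Omega$ is a \emph{rank one element} if it is $\theta$-loxodromic and neither $[v_+]$ nor $[v_-]$ lies in a non-trivial closed segment of $\partial\Omega$.

\begin{proof}[Proof of Theorem \ref{thm:gf}(2)]
Lemma \ref{lem:cone}, applied to the closed cone over $\Omega$ and its dual, shows that a rank one element is $\theta$-contracting. (Elements may reverse the cone, but changing their signs affects no norms.)

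Fix $o$ in the invariant convex set. The Hilbert metric satisfies $2d_\Omega(o,go)=|g|+O(1)$, see \cite[Sec.\ 10]{DGK}. The segment from $o$ to $\gamma o$ is a geodesic which stays near the orbit. So there is a path $1=g_0,\dots,g_l=\gamma$ with bounded steps and $|\gamma|=|g_i|+|g_i^{-1}\gamma|+O(1)$. Splitting $\gamma$ where $|g_i|_\phi$ passes $R$ gives $N(R+R')\le N(R+C)N(R'+C)$. Now apply Lemma \ref{lem:fekete} with $s=0$.
\end{proof}

\section{The proofs of Theorems \ref{thm:reflection} and \ref{thm:roots}}

\subsection{Cartan matrices}
We recall some facts from \cite{Vi} and \cite[Ch.\ 4--6]{Kac}. A \emph{linear reflection group} $W$ is generated by reflections $1-b_s\otimes a_s$, $s\in S$, in the facets of a polyhedral cone $\bigcap_s\{a_s\le0\}$ whose interior is non-empty and disjoint from its non-trivial translates. Then $(W,S)$ is a Coxeter system, with length function $\ell$. The union of the translates of the cone is convex, and is called the \emph{Tits cone}.

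The \emph{Cartan matrix} $A=(a_s(b_t))$ has $2$ on the diagonal. Its other entries are negative on edges of the Coxeter diagram and zero elsewhere. Inequalities between vectors are coordinatewise, and $\partial J$ is the set of nodes outside $J\subset S$ which are adjacent to $J$. Each connected $J\subset S$ has exactly one of the following types, and the type is unchanged by transposing $A$.
\begin{itemize}
\item \emph{Positive type.} Here $W_J$ is finite.
\item \emph{Zero type.} Here $\ker A_J$ is spanned by a vector $\ns_J>0$, and $A_Jx\ge0$ implies $A_Jx=0$. Proper connected subsets have positive type, and $A_J$ is diagonally conjugate to an affine generalized Cartan matrix.
\item \emph{Negative type.} Here $A_Jx<0$ for some $x>0$, and $x\ge0$, $A_Jx\ge0$ imply $x=0$.
\end{itemize}
We assume that $S$ is connected and $W$ is not virtually abelian, so $S$ has negative type. Fix $v,\check v>0$ with $Av<0$ and $A^T\check v<0$, and let $\eta_0:=-\check v^TA>0$.

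The group $W$ acts on $V:=\Rb^S$ by $sx=x-(Ax)_se_s$. It is a linear reflection group both on $V$, with chamber $\{Ax\le0\}$, and on $V^*$, with chamber $\{\eta\ge0\}$. The \emph{root} $we_s$ is non-negative if $\ell(ws)>\ell(w)$, and non-positive otherwise. A \emph{descent} is a move $x\mapsto sx$ with $(Ax)_s>0$. For $x=wv$, such a move is available exactly when $\ell(sw)<\ell(w)$. So every maximal sequence of descents from $wv$ ends at $v$.

Define matrices $M_w\ge0$ by $M_1=0$ and $M_{ws}=M_w+(we_s)e_s^T$ when $\ell(ws)>\ell(w)$. Then $w$ acts on $V$ as $1-M_wA$, and on $\Rb^d$ as $1-\sum(M_w)_{st}\,b_s\otimes a_t$. The second formula, in a realization with independent $a_s$ and independent $b_s$, shows that $M_w$ is well defined. Since $A$ has no non-zero non-negative null vector, $\norm{Awv}\asymp\norm{wv}\asymp1+\norm{M_w}$. It follows that the norms of $w$ on $V$ and on $\Rb^d$ are both comparable to
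\[
\ang w:=\eta_0\,wv .
\]
The two actions also have the same eigenvalues other than $1$. So in order to apply Corollary \ref{cor:norm} and Lemma \ref{lem:fekete}, it is enough to check their hypotheses on $V$.

The function $\ang w$ increases with the Bruhat order, since a reflection which increases length adds a positive multiple of a positive root to $wv$. It is unchanged when $(A,v,\check v,w)$ is replaced by $(A^T,\check v,v,w^{-1})$.

If $J$ has zero type, then $W_J$ is a Euclidean reflection group. The formula for its translations \cite[(6.5.2)]{Kac} gives the following facts.
\begin{itemize}
\item[(A1)] $\#\{p\in W_J:\ell(p)\le t\}\asymp(1+t)^{\#J-1}$.
\item[(A2)] For $p\in W_J$, the matrix $M_p$ is supported on $J\times J$. For large $\ell(p)$, all its entries there are $\asymp\ell(p)^2$.
\item[(A3)] If $(Ax)_J\le0$ and $\ell(p)$ is large, then $\max_{s\in J}(Apx)_s\ge\norm{(Ax)_J}$.
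\end{itemize}
We call a possibly empty set $I\subset S$ \emph{cuspidal} if all its components have zero type.

\subsection{A contracting element}

\begin{proposition}\label{prop:coxcontracting}
The group $W$ has a $\theta$-contracting element.
\end{proposition}

\begin{proof}
Let $c=s_1\cdots s_n$ be a Coxeter element. Its powers are reduced \cite{Sp}. So the periodic gallery spelled by $c$ crosses pairwise distinct walls $(m_j)_{j\in\Zb}$ of the Davis complex, and $cm_j=m_{j+n}$. The reflections in $m_1,\dots,m_n$ generate $W$.

Since $W$ is irreducible, infinite and not affine, $c$ is a rank one isometry of the Davis complex \cite[Sec.\ 4]{CF}. Its axis is therefore contracting \cite{BF}. If the convex set $m_j$ had unbounded projection to the axis, it would pass within a bounded distance of infinitely many points of a $\ang c$-orbit. By local finiteness a power of $c$ would then preserve $m_j$, which is false. Hence $m_i$ and $m_j$ are disjoint when $|i-j|$ is large.

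Choose $l$ so large that each of $m_1,\dots,m_n$ separates $m_{-l}$ from $m_l$. Let $r,r'$ be the reflections in $m_{-l},m_l$. We claim that, in $V$ or in $V^*$, a point $x$ of the closed Tits cone fixed by $r$ and $r'$ is fixed by $W$. Let $a,a_j,a'$ be linear forms defining $m_{-l},m_j,m_l$, where $1\le j\le n$. With suitable signs, the nesting of half-spaces says that on the closed Tits cone
\[
a<0\Rightarrow a_j\le0,\qquad a'>0\Rightarrow a_j\ge0 .
\]
Perturbing $x$ in this convex cone, towards $\{a<0\}$ and towards $\{a'>0\}$, gives $a_j(x)=0$. This proves the claim.

Let $\Cc\subset V$ be the closed convex hull of $W\{x\ge0,\ Ax\le0\}$, and let $\Cc'\subset V^*$ be the closed Tits cone. The cone $\Cc$ consists of non-negative vectors, so $\Cc$ and $\Cc'$ pair non-negatively. Neither contains a non-zero $W$-fixed point. By the claim, neither contains a non-zero point fixed by both $r$ and $r'$.

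Let $f=rr'$. Its eigenvalues are $\lambda,\lambda^{-1},1,\dots,1$. If $|\lambda|=1$, the Perron--Frobenius theorem gives a non-zero $x\in\Cc$ with $rx=r'x$. The roots of $r$ and $r'$ are independent, so both reflections fix $x$, a contradiction. Hence $f$ is $\theta$-loxodromic. The vectors $v_\pm$ span the same plane as the two roots, and the covectors $\xi_\pm$ span the same plane as the two coroots. So Lemma \ref{lem:cone} applies.
\end{proof}

\subsection{Splitting at a prescribed norm}
We first show that an orbit point with no large descent is small, apart from a cuspidal factor.

\begin{lemma}\label{lem:level}
Let $x_n=w_nv$ and $T_n\ge1$, and suppose that every coordinate of $Ax_n$ is at most $T_n$. After passing to a subsequence, there is a cuspidal set $I$ so that:
\begin{enumerate}
\item for each component $J$ of $I$, $(x_n)_J=m_n^J(\ns_J+o(1))$ with $m_n^J/T_n\to\infty$;
\item the shortest element of $W_Iw_n$ has norm $O(T_n)$.
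\end{enumerate}
\end{lemma}

\begin{proof}
Pass to a subsequence so that each coordinate of $x_n/T_n$ either is bounded or tends to infinity. Let $I$ be the set of coordinates of the second kind. Fix a component $I_0$ of $I$, and let $m_n$ be the largest coordinate of $x_n$ on $I_0$. We may assume that $(x_n)_{I_0}/m_n$ converges to a vector $y$. Let $J$ be a component of the support of $y$. On $\partial J$ the coordinates of $x_n$ are $o(m_n)$, so $A_Jy_J\le0$.

We use the following observation twice. If $x\ge0$ and its coordinates on $J$ are all much larger than those on $\partial J$, then $(Ax)_t<0$ for $t\in\partial J$, so there is no descent at $t$.

Let $J_0:=\{s\in J:(A_Jy_J)_s=0\}$, and suppose that $J_0\ne J$. Each component $J_1$ of $J_0$ has $0\ne A_{J_1}y_{J_1}\ge0$, so it has positive type. Thus $W_{J_0}$ is finite, and it moves $x_n$ by $o(m_n)$. For large $n$, induction along a sequence of descents from $x_n$ shows that none occurs in $(J\smallsetminus J_0)\cup\partial J$. So the coordinates on $J$ remain comparable to $m_n$. This is impossible, since the sequence ends at $v$. Hence $A_Jy_J=0$, and $J$ has zero type.

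Write $x_n=p_nx_n'$, where $p_n\in W_J$ and $(Ax_n')_J\le0$. Let $h_n=o(m_n)$ be the sum of the coordinates of $x_n$ on the non-empty set $\partial J$. Pairing with a positive null vector of $A_J^T$ shows that $\norm{(Ax'_n)_J}\asymp h_n$. So $(x'_n)_J$ is within $O(h_n)$ of $\Rb\ns_J$. If it were much larger than $h_n$, then no sequence of descents from $x_n'$ could change a coordinate on $J\cup\partial J$, and again we could not reach $v$. Hence $(x'_n)_J=O(h_n)$.

It follows that $\ell(p_n)\to\infty$, and (A3) gives $h_n\lesssim T_n$. So $\partial J$ is disjoint from $I$, which means that $J=I_0$. This proves (1). Also $(x_n')_J=O(T_n)$, and the components of $I$ act independently, which proves (2).
\end{proof}

\begin{proposition}\label{prop:split}
There is $C>0$ so that if $T,T'\ge1$ and $\ang w\le TT'$, then $w=upw'$, where $\norm u\le CT'$, $\norm{w'}\le CT$, and $p\in W_I$ for a cuspidal set $I$.
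\end{proposition}

\begin{proof}
Start with $(u,x,\eta)=(1,wv,\eta_0)$. As long as $(Ax)_s>T$ for some $s$, replace this triple by $(us,sx,\eta s)$. Throughout, $\eta=\eta_0u$ and $x=u^{-1}wv$, and the lengths of $u$ and $u^{-1}w$ add up to $\ell(w)$. So at each step $\eta_s>0$, and
\[
0<\eta(sx)=\ang w-\eta_s(Ax)_s .
\]
Hence $\eta_s<T'$. The step negates $\eta_s$ and does not decrease the other coordinates of $\eta$. When the process stops, all coordinates of $Ax$ are at most $T$, and all coordinates of $-\eta$ are at most $T'$. Note that $-\eta^T=A^T\check x$, where $\check x=u^{-1}\check v$ for the action defined by $A^T$.

Suppose that the proposition fails, and run this process on a sequence of counterexamples for which $C\to\infty$. Apply Lemma \ref{lem:level} to $x$ and to $\check x$. Along a subsequence we obtain cuspidal sets $I,I'$ and length-additive factorizations
\[
w=u'p'pw',\qquad p'\in W_{I'},\quad p\in W_I,\quad\norm{u'}\lesssim T',\quad\norm{w'}\lesssim T .
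\]
It remains to show that $I\cup I'$ is cuspidal. If it is not, there are distinct components $J\subset I$ and $J'\subset I'$ with connected union. Since $J'\not\subset J$, the set $J'$ meets $\partial J$. The vector $-A\ns_J$ is positive on $\partial J$ and zero elsewhere. So $c:=-\check\ns_{J'}^TA\ns_J>0$, where $\check\ns_{J'}$ is the positive null vector of $A_{J'}^T$.

Delete from $p$ and $p'$ all factors except those in $W_J$ and $W_{J'}$. The resulting element $\tilde w$ is below $w$ in the Bruhat order. By Lemma \ref{lem:level}, $\ang{\tilde w}=m^Jm^{J'}(c+o(1))$, where $m^J/T$ and $m^{J'}/T'$ tend to infinity. This contradicts $\ang{\tilde w}\le\ang w\le TT'$.
\end{proof}

The factor $p$ is virtually unipotent, and in general it cannot be split further. However, the number of choices for it splits in the way we need.

\begin{proof}[Proof of Theorem \ref{thm:reflection}]
In Proposition \ref{prop:split} we may take $u$ shortest in $uW_I$ and $w'$ shortest in $W_Iw'$. Fix such $I,u,w'$, and let $\eta=\eta_0u$ and $x=w'v$. Both $\eta$ and $-Ax$ are positive on $I$. For each component $J$ of $I$, let
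\[
a_J:=\norm{\eta_J}\lesssim T',\qquad b_J:=\norm{(Ax)_J}\lesssim T,\qquad k_J:=(\#J-1)/2 .
\]
For $p=\prod p_J\in W_I$ we have
\begin{equation}\label{eq:middle}
\ang{upw'}=\ang{uw'}+\sum_J\eta\,M_{p_J}(-Ax),
\end{equation}
and all terms are non-negative. If $\ang{upw'}\le TT'$, then (A2) gives $\ell(p_J)^2\lesssim TT'/(a_Jb_J)$. By (A1), the number of such $p$ is
\[
\lesssim\prod_J(T'/a_J)^{k_J}\cdot\prod_J(T/b_J)^{k_J}.
\]
Now take $w'=1$ in \eqref{eq:middle}. It shows that $\norm{up}\lesssim T'$ whenever $\ell(p_J)^2\le T'/a_J$ for all $J$. So, up to a constant factor, the first product is at most the number of elements of $uW_I$ of norm $O(T')$. Likewise, the second is at most the number of elements of $W_Iw'$ of norm $O(T)$.

Sum over the cosets and over $I$. For $\phi=\omega_1$ we obtain
\[
N(R+R')\le C\,N(R+C)\,N(R'+C).
\]
By Proposition \ref{prop:coxcontracting} and Lemma \ref{lem:fekete}, $C_W^\phi>0$. The theorem follows from Corollary \ref{cor:norm}, with $\psi=1$ and with $\rho$ the ratio of the given norm to the operator norm.
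\end{proof}

\subsection{Counting roots}
Suppose now that $A$ has integer entries, and choose each $\ns_J$ integral. We work on $V$, and $\norm z$ denotes the $\ell^1$-norm of a vector $z$. The reflection in a real root $\beta$ is $1-\beta\otimes\beta^\vee$.

\begin{lemma}\label{lem:rootrep}
\leavevmode
\begin{enumerate}
\item If $J$ has zero type, then each $z\in W\ns_J$ equals $u\ns_J$ for some $u$ with $\norm u\lesssim\norm z$.
\item Each positive real root $z$ equals $uy$, where $\norm u\lesssim\norm z$ and $y$ is either a simple root or a real root of a subsystem of zero type.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $(u,x)=(1,z)$, and apply descents $(u,x)\mapsto(us,sx)$ until $x$ is $\ns_J$ or a simple root. Call the final value $y_0$. At each step record the root $\beta=ue_s$, which satisfies $\beta^\vee(z)=(Ax)_s\ge1$. A root and its negative cannot both be recorded. So, by induction, the roots recorded so far are exactly the positive roots which $u^{-1}$ makes negative.

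We claim that $\beta\le2z$. Let $z':=\beta^\vee(z)\beta-z=-usx$. If $z'\le0$, as always happens in case (1), then $\beta\le z$. Otherwise $z'$ is a root which was recorded earlier, and
\[
1\le z'^\vee(z)=z^\vee(z')=\beta^\vee(z)\,z^\vee(\beta)-2 .
\]
Call $\beta$ \emph{balanced} if $\beta^\vee(z)=z^\vee(\beta)$. The root $z'$ is balanced. If $\beta$ is balanced too, then $\beta^\vee(z)\ge2$, so $2\beta\le z+z'$. By induction all balanced recorded roots are at most $z$. In general, therefore, $\beta\le z+z'\le2z$.

As in the proof of Proposition \ref{prop:split}, the claim shows that the coordinates of $-\eta_0u$ are bounded above by $O(\norm z)$. By Lemma \ref{lem:level} for $A^T$, the final element has the form $up$, where $p\in W_I$, the set $I$ is cuspidal, $u$ is shortest in $uW_I$, and $\norm u\lesssim\norm z$. The constant is uniform, since otherwise we could apply the lemma to a sequence of counterexamples.

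If $y_0=e_t$ with $t\in I$, take $y=py_0$. Otherwise $(Ay_0)_I\le0$. Delete the factors $p_{J'}$ of $p$ for which $(Ay_0)_{J'}=0$, as these fix $y_0$. With $\eta=\eta_0u$, we have
\[
\eta_0z=\eta y_0+\sum_{J'}\eta\,M_{p_{J'}}(-Ay_0).
\]
By (A2), $\norm{\eta_{J'}}\ell(p_{J'})^2\lesssim\norm z$ for each remaining factor. So $\norm{up}\lesssim\norm z$ by \eqref{eq:middle}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:roots}]
It is enough to count the vectors of norm at most $T$ in the orbit of one simple root $y$. Let $H$ be the stabilizer of $y$. Call $z\in Wy$ \emph{$B$-good} if $z=wy$ for some $w$ with $\norm w\le B\norm z$.

We first bound the number of roots which are not $B$-good. If there is no affine submatrix, then by Lemma \ref{lem:rootrep} there are none for large $B$. In general, the real roots of a subsystem $J$ of zero type form finitely many classes modulo $\Zb\ns_J$. So a root $z$ which is not $B$-good has the form $u(y'+n\ns_J)$, where $y'$ is bounded, $\norm u\lesssim\norm z$, and $|n|\ge B'$, with $B'\to\infty$ as $B\to\infty$. Hence $\norm{u\ns_J}\lesssim\norm z/B'$.

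The stabilizer of $\ns_J$ is generated by the simple reflections which fix it, and these preserve $\Rb^J$. So $u\ns_J$ determines the subspace $u\Rb^J$, which contains $O(T/\norm{u\ns_J})$ real roots of norm at most $T$. By Lemma \ref{lem:rootrep}(1), the orbit $W\ns_J$ has $O(t^\delta)$ points of norm at most $t$. Since $\delta>1$, summing shows that only $O(B'^{1-\delta}T^\delta)$ roots of norm at most $T$ are not $B$-good.

Now fix $B$, and let
\[
\psi(w):=\max\Big\{0,\,2B\frac{\norm{wy}}{\norm w}-1\Big\},\qquad
n_B(T):=\sum_{\norm{wy}\le T}\frac{\psi(w)}{\max\{1,\sum_{h\in H}\psi(wh)\}} .
\]
Each root of norm at most $T$ contributes at most $1$ to $n_B(T)$, and contributes exactly $1$ if it is $B$-good. So it suffices to prove that $T^{-\delta}n_B(T)$ has a finite positive limit for all large $B$. Only elements with $\norm w\le2BT$ contribute.

Fix $k$ with $2^k$ much larger than $B$, and fix $\epsilon>0$. By (S1), Lemma \ref{lem:summable} and Theorem \ref{thm:limit}, there is a finite set $\Bc'\subset\Bc_k$ so that, for large $T$, all but $\epsilon T^\delta$ of these elements have the form $w=ab$ with $a\in\Ac$ and $b\in\Bc'$. For such $w$, suppose that $\psi(w)$ and $\psi(wh)$ are both positive, and put $g=bh$.
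\begin{itemize}
\item If $\pi(g)\ge0$, then Lemma \ref{lem:tree} gives $\norm a\norm g\asymp\norm{wh}\lesssim B\norm w$. So $\norm g\lesssim B\norm b$.
\item If $\pi(g)\le0$, then Lemma \ref{lem:tree} gives $\norm{g^{-1}b}\asymp\norm{g^{-1}}\norm b$. Also $\norm{by}\gtrsim\norm b/B$, and $b/\norm b$ is within $O(2^{-k})$ of a rank one map. So
\[
1=\norm{g^{-1}by}\gtrsim\norm{g^{-1}}\norm b/B .
\]
\end{itemize}
In both cases $h$ lies in a finite set $H_0\ni1$ depending only on $B$ and $\epsilon$.

Replacing $H$ by $H_0$ therefore changes $n_B(T)$ by at most $\epsilon T^\delta$. The new summand is a continuous function of $[w]$, so Corollary \ref{cor:norm} applies with $\rho(w)=\max\{\norm{wy}/\norm w,1/(2B)\}$. Letting $\epsilon\to0$ shows that $T^{-\delta}n_B(T)$ converges.

Finally, the support of $\bar\mu$ is $W$-invariant and $Wy$ spans $V$. So $\xi_{\alpha_1}(x)y\ne0$ on a set of positive $\bar\mu$-measure. By Corollary \ref{cor:norm}, for large $B$ there is $c>0$ so that at least $cT^\delta$ elements satisfy $\norm{wy}\le T$ and $\psi(w)\ge1$. Take $\epsilon<c/2$. At least half of these elements then have denominator $O(B\,\#H_0)$ in $n_B(T)$, so the limit is positive.
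\end{proof}

\end{document}
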